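\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{eg}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\bfa}{\mathbf a}
\newcommand{\bfs}{\mathbf s}
\newcommand{\bfl}{{\boldsymbol\ell}}
\newcommand{\one}{\mathbf 1}
\newcommand{\calA}{\mathcal A}
\newcommand{\calD}{\mathcal D}
\newcommand{\calH}{\mathcal H}
\newcommand{\calK}{\mathcal K}
\newcommand{\calL}{\mathcal L}
\newcommand{\calN}{\mathcal N}
\newcommand{\calP}{\mathcal P}
\newcommand{\calR}{\mathcal R}
\newcommand{\calU}{\mathcal U}
\newcommand{\DZ}{\mathcal{DZ}}
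\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\lcm}{lcm}

\begin{document}

\title[Almost all multiple zeta values at level $N$]{Linear Relations among Almost All\\ Multiple Zeta Values at Level $N$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gangl, Kaneko and Zagier studied double zeta values through a formal vector space defined by the double shuffle relations, and Yuan and Zhao extended this space to every level $N$. Whether the real numbers satisfy further relations is a question of transcendence theory. We answer it for almost all residue classes. Fix a bound on the weight and a finite subset of $\GL_2(\Z)$. We prove that, for all but $O(N^{2-\varepsilon})$ pairs of residues modulo $N$, the double shuffle relations generate all $\Q$-linear relations among the real double zeta values attached to the translates of the pair by this subset. No bound is imposed on the coefficients. In arbitrary depth we show that the corresponding relations all come from dissections of cones and partial fractions. Both results follow from a specialization theorem for multiple Hurwitz zeta functions, which we prove by means of difference equations and an interpolation determinant.
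\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Multiple zeta values satisfy many linear relations with rational coefficients, and the main open problem about them is to show that we know all of these. In depth two, Gangl, Kaneko and Zagier \cite{GKZ} organized the known relations by means of a formal vector space and connected this space with modular forms. Kaneko and Tasaka \cite{KT} carried the theory over to level $2$, and Yuan and Zhao \cite{YZ} to an arbitrary level $N$. The numbers in question are
\begin{equation}\label{equ:mzv}
\zeta_N^{\bfa}(\bfs)=\sum_{\substack{n_1>\dots>n_d>0\\ n_j\equiv a_j \ (\mathrm{mod}\ N)}}\frac1{n_1^{s_1}\cdots n_d^{s_d}},
\end{equation}
where $\bfa\in(\Z/N\Z)^d$ and the index $\bfs$ is \emph{admissible}: its entries are positive integers and $s_1\ge2$. The depth is $d$ and the weight is $|\bfs|=s_1+\dots+s_d$. The formal double zeta space $\DZ(N)_k$ of \cite{YZ} is generated by symbols $Z^a_k$ and $Z^{a,b}_{r,s}$, with $r,s\ge1$ and $r+s=k$, subject to the double shuffle relations
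\begin{equation}\label{equ:DS}
Z^{a,b}_{r,s}+Z^{b,a}_{s,r}+\delta_{a,b}Z^a_k=\sum_{\substack{i+j=k\\ i,j\ge1}}\left(\binom{i-1}{r-1}Z^{a+b,b}_{i,j}+\binom{i-1}{s-1}Z^{a+b,a}_{i,j}\right).
\end{equation}

Much is known about the formal and motivic versions of \eqref{equ:mzv}; see \cite{Go,DG,Zh} for general $N$, and \cite{Br,Wi} for $N=1$. Results of that kind produce relations among the real numbers but cannot exclude further ones. For the real numbers the problem is open already in depth one, where it is the conjecture of Chowla and Milnor (see \cite{GMR}). Theorems such as those of Ball and Rivoal \cite{BR} and Fischler \cite{Fi} show that a large family of zeta values spans a space of large dimension, but the dimension obtained is a small fraction of the expected one.

The main goal of this paper is to determine the relations among the real numbers exactly, for almost all residues. Observe that \eqref{equ:DS} only links pairs of residues in one orbit of $\GL_2(\Z)$. Fix a bound on the weight and a finite subset of $\GL_2(\Z)$, and attach to a pair $(a,b)$ the double zeta values at its translates by this subset. Theorem~\ref{thm:double} says that \emph{for all but $O(N^{2-\varepsilon})$ pairs $(a,b)$, every $\Q$-linear relation among these real numbers follows from \eqref{equ:DS}}. Theorem~\ref{thm:frames} gives the complete list of relations in the analogous situation in every depth. Theorem~\ref{thm:words} says that for almost all $a_1,\dots,a_g$ the values of bounded weight whose residues lie among $a_1,\dots,a_g$ are linearly independent together with $1$. In particular, almost all multiple zeta values at level $N$ of a given index are irrational.

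These theorems fall short of the full conjectures in two respects. They do not name a pair that is not exceptional, so they say nothing at level one. They also concern families whose size is fixed as $N$ grows, so they do not give the dimension of the span of all values at level $N$.

The idea is to view \eqref{equ:mzv} as the value at $\bfa/N$ of a meromorphic function that satisfies difference equations. A relation at one point then propagates to all its integer translates. We use $n$ translates and let $n$ tend to infinity with $N$ fixed, so that the unknown size of the coefficients plays no role. Several ingredients are classical. Passing to monomials of high degree and the zero estimate follow the method of Siegel and Shidlovskii \cite{Sh}. The determinant is an interpolation determinant in the sense of Laurent \cite{La}, used to count points as in Bombieri and Pila \cite{BP}. The closest model for our specialization theorem is Bombieri's theorem on $G$-functions \cite{Bo}, which applies to points very close to the origin.

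The paper is organized as follows. Section~\ref{sec:hurwitz} introduces the functions. In Section~\ref{sec:lattice} we realize the double shuffle relations as identities between piecewise rational functions, and in Section~\ref{sec:functional} we find the functional equations of our functions. Section~\ref{sec:lines} restricts the functions to lines. The main theorems are stated in Section~\ref{sec:main} and reduced there to a key result about one line. This result is proved in Section~\ref{sec:key}, apart from a problem of linear algebra which we solve in the last section.

\section{The multiple zeta values at level $N$ and Hurwitz sums}\label{sec:hurwitz}

Fix $g\ge1$ and let $\alpha=(\alpha_1,\dots,\alpha_g)$ be the coordinates on $\CC^g$. Let $\Lambda$ be the lattice of linear forms in $\alpha$ with integer coefficients. An \emph{affine form} is a polynomial of degree at most one with rational coefficients. Let $\calR$ be the ring obtained from $\Q[\alpha]$ by inverting all nonzero affine forms. For $w\in\Z^g$ we write $\sigma_wf(\alpha)=f(\alpha+w)$ and call $\sigma_w$ a \emph{shift}.

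Given a finite set $\calL\subset\Lambda\setminus\{0\}$, a point $\beta$ is \emph{regular} if $\ell(\beta)\notin\Z$ for all $\ell\in\calL$. This property is invariant under $\Z^g$. We shall enlarge $\calL$ finitely many times, always independently of $N$. In this way we can arrange that a given nonconstant affine form takes no integer value at regular points. Among the $N^g$ \emph{grid points} $\bfa/N$ with $\bfa\in\{0,\dots,N-1\}^g$, only $O(N^{g-1})$ fail to be regular or lie on a given algebraic hypersurface.

\begin{defn}
A meromorphic function $f$ on $\CC^g$ is \emph{tame} if there is a finite product $S$ of functions $\sin\pi\ell$, with $\ell\in\Lambda\setminus\{0\}$, such that $Sf$ is entire and $|Sf|\le Ce^{C|\alpha|}$ for some $C$. Put $\calU_{-1}=0$. For $d\ge0$ let $\calU_d$ be the $\calR$-module generated by the tame functions $f$ such that $\sigma_wf-f\in\calU_{d-1}$ for all $w\in\Z^g$. Let $\calU$ be the union of the $\calU_d$.
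\end{defn}

The tame functions form an $\calR$-algebra stable under shifts. By induction, the modules $\calU_d$ increase and are stable under shifts. The identity
\[
\sigma_w(ff')-ff'=(\sigma_wf-f)\,\sigma_wf'+f\,(\sigma_wf'-f')
\]
gives $\calU_d\,\calU_{d'}\subset\calU_{d+d'}$. Thus $\calU$ is an algebra, and it contains $\CC$.

Call $x\in\Lambda+\Z$ \emph{allowed} if it is nonconstant or a positive integer. For allowed forms $x_1,\dots,x_d$ and an admissible index $\bfs$ we define the \emph{Hurwitz sum}
\begin{equation}\label{equ:H}
H(\bfs;x_1,\dots,x_d)=\sum_{m_1\ge\dots\ge m_d\ge0}\ \prod_{j=1}^d\frac1{(x_j+m_j)^{s_j}}.
\end{equation}

\begin{prop}\label{prop:HinU}
Every Hurwitz sum belongs to $\calU$.
\end{prop}

\begin{proof}
Consider more generally the sums
\begin{equation}\label{equ:gensum}
\sum_{m_1\ge\dots\ge m_d\ge0}f_1(m_1)\cdots f_d(m_d),
\end{equation}
where each $f_j(m)$ is a nonempty product of factors $(x+m)^{-1}$ with $x$ allowed, and $f_1$ has at least two factors. For $x\in\CC$ and an integer $m\ge0$ we have
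\[
\left|\frac{\sin\pi x}{x+m}\right|\le\frac{2\pi(1+|x|)e^{\pi|x|}}{1+m},
\]
as one sees by separating the cases $m\ge2|x|+1$ and $m<2|x|+1$. Hence \eqref{equ:gensum} converges normally after multiplication by the product of the $\sin\pi x$ over its nonconstant factors, and it is tame.

Let $\calH_d$ be the $\calR$-module generated by the sums \eqref{equ:gensum} of depth at most $d$, with $\calH_0=\calR$. We prove $\calH_d\subset\calU_d$ by induction. By partial fractions in $m$, the module $\calH_d$ is generated modulo $\calH_{d-1}$ by convergent sums in which $f_j(m)=(x_j+m)^{-s_j}$ for each $j$, except that $f_1$ may also be $(x+m)^{-1}-(x'+m)^{-1}$. A shift changes each nonconstant form in such a sum by an integer. So it suffices to show that replacing one form $x$ by $x+1$ in $f_j$ changes the sum by an element of $\calH_{d-1}$.

Let $f(m)=(x+m)^{-s}$ be the term concerned. The difference telescopes:
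\[
\sum_{m_{j+1}\le m\le m_{j-1}}\big(f(m)-f(m+1)\big)=f(m_{j+1})-f(m_{j-1}+1),
\]
where $m_{d+1}=0$ and the last term is absent if $j=1$. Absorbing these two terms into $f_{j+1}$ and $f_{j-1}$ gives elements of $\calH_{d-1}$.
\end{proof}

Now let $\bfl=(\ell_1,\dots,\ell_d)\in\Lambda^d$, and let $\calL$ contain the nonzero forms among the $\ell_j$ and $\ell_j-\ell_{j+1}$. A \emph{cell} is a connected component of the set of regular points in $\R^g$. Only finitely many cells meet the unit cube. For each cell there are unique forms $x_j\in\ell_j+\Z$ with $0<x_d\le1$ and $0<x_j-x_{j+1}\le1$ on it. At a point $\beta$ of the cell, the sequences $y_1>\dots>y_d>0$ with $y_j\in\ell_j(\beta)+\Z$ are exactly the sequences $x_j(\beta)+m_j$ with $m_1\ge\dots\ge m_d\ge0$. Therefore
\begin{equation}\label{equ:value}
N^{|\bfs|}\,\zeta_N^{\bfl(\bfa)}(\bfs)=H(\bfs;x_1,\dots,x_d)(\bfa/N)
\end{equation}
whenever $\bfa/N$ lies in the cell. We call this function the Hurwitz sum of $(\bfl,\bfs)$ for the cell.

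\section{Double zeta space of a lattice}\label{sec:lattice}

In this section $g=2$. For $k\ge2$ let $\calD_k$ be the $\Q$-vector space generated by symbols $Z^{x,y}_{r,s}$, where $(x,y)$ is a basis of $\Lambda$, $r,s\ge1$ and $r+s=k$, subject to
\begin{equation}\label{equ:DSlattice}
Z^{x,y}_{r,s}+Z^{y,x}_{s,r}=\sum_{\substack{i+j=k\\ i,j\ge1}}\left(\binom{i-1}{r-1}Z^{x+y,y}_{i,j}+\binom{i-1}{s-1}Z^{x+y,x}_{i,j}\right).
\end{equation}
If $x(\bfa)\not\equiv y(\bfa)\pmod N$, then evaluating the forms at $\bfa$ turns \eqref{equ:DSlattice} into \eqref{equ:DS}.

We attach to each symbol a function on $\R^2$, considered up to sets of measure zero:
\[
\varphi(Z^{x,y}_{r,s})=\frac{\one_{x>y>0}}{x^ry^s}.
\]
Both sides of \eqref{equ:DSlattice} are sent to $\one_{x>0,\,y>0}/(x^ry^s)$, the left side by cutting the quadrant in two and the right side by partial fractions. So $\varphi$ is defined on $\calD_k$. This reading of the double shuffle relations is well known; see \cite{GPZ}.

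\begin{prop}\label{prop:inj}
The map $\varphi$ is injective on $\calD_k$.
\end{prop}

\begin{proof}
For a basis $(x,y)$, call $\{\pm x,\pm y\}$ an edge and $\{\pm x,\pm y,\pm(x+y)\}$ a triangle. These are the edges and triangles of the Farey tessellation, whose dual graph is a tree. Assign $Z^{x,y}_{r,s}$ to the triangle $\{\pm x,\pm y,\pm(x-y)\}$, and let $V_\Delta$ be the free vector space on the symbols assigned to $\Delta$.

The kernels of the forms in $\Delta$ cut $\R^2$ into six sectors. Each has the shape $\{x>0,\ y>0\}$ with $x,y,x+y\in\Delta$. The symbols of $\Delta$ supported on it give the functions $(x+y)^{-i}x^{-j}$ and $(x+y)^{-i}y^{-j}$. These are linearly independent, as their poles along $x=0$ and $y=0$ show. Hence $\varphi$ is injective on $V_\Delta$.

For an edge $e=\{\pm x,\pm y\}$ let $W_e$ be the space of functions which, on each of the four quadrants of $e$, are combinations of the $x^{-r}y^{-s}$ with $r,s\ge1$ and $r+s=k$. The two sides of \eqref{equ:DSlattice} belong to the two triangles containing $e$. So every element of $W_e$ has a unique preimage in each of these two spaces $V_\Delta$, and the two preimages are equal in $\calD_k$.

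Suppose that $\varphi(\sum z_\Delta)=0$, where $z_\Delta\in V_\Delta$ and $\Delta$ runs over a finite subtree. We use induction on its size. If it has one triangle, then $z_\Delta=0$. Otherwise let $\Delta$ be a leaf, attached along $e=\{\pm x,\pm y\}$, with third vertex $\pm w$. This vertex belongs to no other triangle of the subtree. Hence the rational functions that make up $\varphi(z_\Delta)$ have no pole along $w=0$, and they do not change across the two rays of this line. They are homogeneous of degree $-k$ with poles of order at most $k-1$ along $x=0$ and $y=0$. Thus $\varphi(z_\Delta)\in W_e$. We may therefore move $z_\Delta$ to the neighbouring triangle and remove the leaf.
\end{proof}

\section{Functional equations of the Hurwitz sums}\label{sec:functional}

Let $g$ be arbitrary again. A \emph{frame} is a tuple $\bfl=(\ell_1,\dots,\ell_d)$ which is part of a basis of $\Lambda$. To a frame and an admissible index we attach the function
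\[
\varphi_{\bfl,\bfs}=\frac{\one_{\ell_1>\dots>\ell_d>0}}{\ell_1^{s_1}\cdots\ell_d^{s_d}}
\]
on $\R^g$, again up to sets of measure zero. The \emph{type} of $(\bfl,\bfs)$ consists of the weight $|\bfs|$ and the sublattice spanned by $\bfl$. We allow $d=0$, in which case the function, the Hurwitz sum and the zeta value are all $1$.

We need the following theorem of Brion and Vergne \cite[Theorem 1]{BV}. \emph{Suppose that a linear combination of fractions $1/\prod\ell_j^{s_j}$ on $\CC^d$, in each of which the linear forms $\ell_j$ span the dual space, is also a sum of fractions $P/\prod\ell_j^{s_j}$, where $P$ is a polynomial and the $\ell_j$ do not span. Then it is zero.}

\begin{prop}\label{prop:frames}
Let $(\bfl_i,\bfs_i)$ be finitely many pairs as above, and suppose that the functions $\varphi_i=\varphi_{\bfl_i,\bfs_i}$ of each type are linearly independent over $\Q$. Then, for each cell, their Hurwitz sums $H_i$ are linearly independent over $\CC(\alpha)$.
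\end{prop}

\begin{proof}
Suppose that $\sum P_iH_i=0$ with polynomials $P_i$, and discard the terms with $P_i=0$. Among the remaining types choose a sublattice $\Lambda'$ of maximal rank $d$, and then the largest weight $k$ occurring with $\Lambda'$. Clearly $d\ge1$. After a change of basis we may write $\alpha=(x,z)\in\CC^d\times\CC^{g-d}$, where the coordinates of $x$ span $\Lambda'$. Let $(x_0,z_1)$ be a point of the cell. If $\bfl_i$ spans $\Lambda'$, write $\varphi_i=\one_{C_i}\rho_i$ with a cone $C_i\subset\R^d$ and a fraction $\rho_i$. Then
\[
H_i=\sum_{m\in\Z^d}\one_{C_i}(x_0+m)\,\rho_i(x+m).
\]

Fix $m_0\in\Z^d$. Fix also $z_0$ such that $\ell(0,z_0)\notin\Z$ for every form $\ell\notin\Lambda'$ in our frames. We look at the germs at $u=0$ of the functions $H_i(u-m_0,z_0)$. Call a germ \emph{degenerate} if it is a finite sum of holomorphic germs divided by products of linear forms which do not span.

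If $\bfl_i$ does not span $\Lambda'$, then fewer than $d$ of its forms lie in $\Lambda'$, and only these produce poles near $u=0$. So the germ of $H_i$ is degenerate. If $\bfl_i$ spans $\Lambda'$, group the terms with $m\ne m_0$ according to the set of forms of $\bfl_i$ that vanish at $m-m_0$. This set is never the whole frame, so the sum of these terms is degenerate. It follows that
\[
\sum_{\bfl_i\text{ spans }\Lambda'}P_i(u-m_0,z_0)\,\one_{C_i}(x_0+m_0)\,\rho_i(u)
\]
is degenerate. Taking the homogeneous part of degree $-k$ and applying the theorem of Brion and Vergne, we get
\[
\sum_{i\text{ of type }(k,\Lambda')}P_i(-m_0,z_0)\,\one_{C_i}(x_0+m_0)\,\rho_i=0.
\]
The walls of the $C_i$ cut $\R^d$ into open chambers. For each chamber, the points $(-m_0,z_0)$ with $x_0+m_0$ in that chamber are Zariski dense in $\CC^g$. Hence $\sum P_i(\beta)\varphi_i=0$ for every $\beta\in\CC^g$, the sum being over the type $(k,\Lambda')$. But the $\varphi_i$ have rational coefficients, so they remain independent over $\CC$. This is a contradiction.
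\end{proof}

We also want to allow repeated residues. Consider words $w=(s_1,i_1)\cdots(s_d,i_d)$ with $(s_1,\dots,s_d)$ admissible or empty and $1\le i_j\le g$. Fix a cell inside the unit cube, and let $H_w$ be the Hurwitz sum attached to this index and the forms $\alpha_{i_1},\dots,\alpha_{i_d}$. For $g=1$ the next result is in \cite{Bou}.

\begin{prop}\label{prop:words}
The functions $H_w$ are linearly independent over $\CC(\alpha)$.
\end{prop}

\begin{proof}
Let $\sigma$ be the shift by $(1,\dots,1)$. On the cell, $H_w$ is a sum over $y_1>\dots>y_d>0$, and $\sigma H_w$ is the part where $y_d>1$. Separating the variables smaller than $1$, we obtain
\[
\sigma H_{u(s,i)}=H_{u(s,i)}-\alpha_i^{-s}H_u+\cdots,
\]
where the dots are an $\calR$-linear combination of the $H_{u'}$ for shorter prefixes $u'$.

Take a nontrivial relation $\sum c_wH_w=0$ in which the maximal length $d$ is as small as possible, with as few words of length $d$ as possible. Normalize the coefficient of one such word to be $1$. Applying $\sigma-1$ must give the trivial relation. So the $c_w$ of length $d$ are $\sigma$-invariant, that is, they depend only on the differences $\alpha_i-\alpha_1$. Moreover
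\[
\sigma c_u-c_u=\sum_{s,i}c_{u(s,i)}\,\alpha_i^{-s}
\]
for each $u$ of length $d-1$. View both sides as rational functions of $\alpha_1$ over the field of the differences. On the left, the polar coefficients of any given order add up to zero over each class of poles modulo $\Z$. On the right, the poles lie in distinct classes. Hence all $c_{u(s,i)}$ vanish, a contradiction.
\end{proof}

\section{Restriction to lines}\label{sec:lines}

Let $B$ be a localization of $\Q[\alpha]$ which is stable under shifts, and let $M$ be a $B$-module on which the shifts act semilinearly. A well-ordered family $(e_i)$ in $M$ is \emph{triangular} if $\sigma_we_i-e_i$ lies in $M_{<i}=\sum_{j<i}Be_j$ for all $i$ and all unit vectors $w$. By induction on $i$, the same then holds for all $w\in\Z^g$.

\begin{lem}\label{lem:free}
A nonzero ideal of $B$ which is stable under shifts equals $B$. If $M$ is generated by a triangular family $(e_i)$, then the $e_i$ with $e_i\notin M_{<i}$ form a triangular basis of $M$.
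\end{lem}

\begin{proof}
Such an ideal contains a nonzero polynomial, and repeated differences lead to a nonzero constant. The annihilator of $e_i$ modulo $M_{<i}$ is stable under shifts, so it is $0$ or $B$.
\end{proof}

By the recursive definition of $\calU$, every finite subset of $\calU$ lies in an $\calR$-module generated by a finite triangular family starting with $1$. Hence it lies in a submodule of $\calU$ with a triangular basis $e_1=1,e_2,\dots,e_T$.

A \emph{cocycle} is a map $c:\Z^g\to\calR$ with $c(w+w')=c(w)+\sigma_wc(w')$. A \emph{coboundary} is a cocycle $w\mapsto\sigma_w\rho-\rho$ with $\rho\in\calR$. Let $\ell\in\Lambda$ be primitive with positive first nonzero coefficient, let $b\in\Q\cap[0,1)$, and let $s\ge1$. Then
\[
\psi_{\ell,b,s}(w)=\sum_{0\le i<\ell(w)}(\ell+b+i)^{-s}-\sum_{\ell(w)\le i<0}(\ell+b+i)^{-s}
\]
is a cocycle. The next lemma is an additive version of the Ore--Sato theorem; compare \cite{Ch} for two variables.

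\begin{lem}\label{lem:cocycle}
Every cocycle is the sum of a coboundary and a $\Q$-linear combination of the $\psi_{\ell,b,s}$.
\end{lem}

\begin{proof}
We use induction on $g$, the case $g=0$ being empty. Let $\calR'$ be the analogue of $\calR$ for $\alpha_2,\dots,\alpha_g$. Put $w_1=(1,0,\dots,0)$ and $\sigma=\sigma_{w_1}$. By partial fractions in $\alpha_1$, the quotient $\calR/(\sigma-1)\calR$ is the free $\calR'$-module on the classes of the $(\alpha_1+\lambda)^{-s}$. Here $s\ge1$, and $\lambda$ runs over the affine forms in $\alpha_2,\dots,\alpha_g$ modulo $\Z$.

The class of $c(w_1)$ is fixed by all shifts, because $(\sigma_w-1)c(w_1)=(\sigma-1)c(w)$. Each $\lambda$ is fixed modulo $\Z$ by a subgroup of finite index. So the coefficients of this class are rational numbers, constant on the orbits of $\Z^g$. Each orbit consists of the classes of $((\ell+b+i)/q)^{-s}$, $0\le i<q$, for some $\ell,b,s$ with $q=\ell(w_1)>0$. Thus the class of $c(w_1)$ is a rational combination of the classes of the $\psi_{\ell,b,s}(w_1)$.

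After subtracting this combination and a coboundary we have $c(w_1)=0$. Then every $c(w)$ is fixed by $\sigma$, so $c$ is a cocycle of $\Z^{g-1}$ with values in $\calR'$.
\end{proof}

\begin{prop}\label{prop:line}
Let $e_1,\dots,e_T$ be a triangular basis of an $\calR$-module $M\subset\calU$. One can choose $v\in\Z^g$ and $\calL$ so that, for every regular $\beta\in\Q^g$, the functions $t\mapsto e_i(\beta+tv)$ are linearly independent over $\Q(t)$.
\end{prop}

\begin{proof}
For any $\calR$-module $M$ with a finite triangular basis, let $M_{\beta,v}$ be the $\Q(t)$-vector space with basis $e_1,\dots,e_T$. Substituting $\alpha=\beta+tv$ in the matrix of $\sigma_v$ gives a semilinear operator $\sigma$ on it, with $\sigma t=t+1$. The same substitution restricts any given element of $M$ to $M_{\beta,v}$, once $\calL$ is large enough.

We claim that the shift-invariant elements of $M$ form a finite-dimensional $\Q$-vector space, and that their restrictions are all the $\sigma$-invariant vectors of $M_{\beta,v}$. Here $v$ must avoid finitely many hyperplanes, and $\calL$ may depend on $v$.

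We prove the claim by induction on $T$, starting from $T=0$. Let $u_1,\dots,u_p\in M$ lift a basis of the invariants of $M/\calR e_1$. Then $\sigma_wu_j-u_j=c_j(w)e_1$ for cocycles $c_j$. By Lemma~\ref{lem:cocycle} we may choose the lifts so that each $c_j$ is a rational combination of the $\psi_{\ell,b,s}$. Take $v$ with $\ell(v)\ne0$ for all the forms $\ell$ that occur. Enlarge $\calL$ so that the nonconstant forms
\[
\ell(v)(\ell'+b')-\ell'(v)(\ell+b)\qquad(\ell\ne\ell')
\]
take no integer value at regular points. On the line $\beta+tv$, the function $\psi_{\ell,b,s}(v)$ has $|\ell(v)|$ poles, distinct modulo $\Z$, and different pairs $(\ell,b)$ give different classes of poles. Hence these functions are linearly independent over $\Q$ modulo $(\sigma-1)\Q(t)$.

By induction, an invariant vector of $M_{\beta,v}$ has the form $\sum q_ju_j+\rho(t)e_1$ with $q_j\in\Q$. Its invariance means that $\sum q_jc_j(v)+(\sigma-1)\rho=0$ on the line. So $\sum q_jc_j=0$ and $\rho$ is constant, and the vector is the restriction of an invariant of $M$. The invariants of $M$ have dimension at most $p+1$. This proves the claim.

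Now let $M\subset\calU$. Its invariants $f$ are tame and periodic. For a common sine product $S$, the functions $Sf$ are entire, of exponential type, and periodic under $2\Z^g$. So they are trigonometric polynomials $\sum_\kappa b_\kappa e^{\pi i\kappa\cdot\alpha}$, with $\kappa$ in a fixed finite set. We also require the numbers $\kappa\cdot v$ to be distinct. Then no nonzero invariant vanishes identically on a line $\beta+tv$.

Finally, the relations among the functions $e_i(\beta+tv)$ form a $\sigma$-stable subspace of $M_{\beta,v}$. If it is nonzero, take a vector in it whose last nonzero coordinate equals $1$ and has the smallest possible index. This vector is $\sigma$-invariant, which contradicts what we have just shown.
\end{proof}

\section{Linear relations of multiple zeta values at level $N$}\label{sec:main}

We can now state our main results. In each of them, $\varepsilon>0$ and the implied constant depend on the given finite family but not on $N$.

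\begin{thm}\label{thm:special}
Let $F_1,\dots,F_m\in\calU$ be linearly independent over $\Q(\alpha)$. Then for all but $O(N^{g-\varepsilon})$ grid points $\bfa/N$, the numbers $F_1(\bfa/N),\dots,F_m(\bfa/N)$ are defined and linearly independent over $\Q$.
\end{thm}

\begin{proof}
The $F_i$ lie in a submodule of $\calU$ with a triangular basis $e_1=1,e_2,\dots,e_T$. Their coefficient matrix has a nonzero minor of size $m$, which vanishes at only $O(N^{g-1})$ grid points. So it suffices to treat the $e_i$.

Choose $v$ and $\calL$ by Proposition~\ref{prop:line}. Enlarge $\calL$ so that it contains the forms in a common sine product $S$ for the $e_i$. Write the denominators in the matrices of the unit shifts as products of affine forms with integer coefficients, and add their nonzero linear parts to $\calL$.

Call a regular point $\beta\in\Q^g$ \emph{exceptional} if the numbers $e_i(\beta)$ are linearly dependent over $\Q$. The values at $\beta$ and at $\beta+w$ differ by an invertible rational matrix, so this property depends only on $\beta$ modulo $\Z^g$. We shall prove in Theorem~\ref{thm:key} that, for every regular grid point $\beta$, there are only $O(N^{1-\varepsilon})$ classes $j\in\Z/N\Z$ for which $\beta+jv/N$ is exceptional. The same bound then holds for every grid point, since we may replace $\beta$ by any $\beta+jv/N$ modulo $\Z^g$. Summing over all $N^g$ grid points counts each exceptional grid point $N$ times. The theorem follows.
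\end{proof}

\begin{thm}\label{thm:frames}
Let $(\bfl_i,\bfs_i)$ be finitely many pairs, each consisting of a frame and an admissible index. For all but $O(N^{g-\varepsilon})$ elements $\bfa\in(\Z/N\Z)^g$, the following are equivalent for all rational numbers $c_i$:
\begin{enumerate}
\item[\upshape(i)] $\sum_ic_i\,\zeta_N^{\bfl_i(\bfa)}(\bfs_i)=0$;
\item[\upshape(ii)] for every type, the sum of the $c_i\varphi_{\bfl_i,\bfs_i}$ of that type is zero.
\end{enumerate}
\end{thm}

\begin{proof}
Let $\bfa/N$ be regular. An identity as in (ii), for a sublattice $\Lambda'$ of rank $d$, is an identity of functions on $\mathrm{Hom}(\Lambda',\R)\cong\R^d$ which holds everywhere off the walls of the cones. The image of $\bfa/N+\Z^g$ in this space avoids the walls. Summing over this image gives the corresponding relation among the zeta values. So (ii) implies (i).

For the converse we may therefore assume that the functions of each type are linearly independent, and we must show that all the values are linearly independent. This follows from \eqref{equ:value}, Proposition~\ref{prop:frames} and Theorem~\ref{thm:special}, applied to each of the finitely many cells.
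\end{proof}

\begin{thm}\label{thm:double}
Fix $k\ge3$ and a finite set $G$ of bases $(x,y)$ of the lattice of integral linear forms in two variables. For all but $O(N^{2-\varepsilon})$ pairs $\bfa\in(\Z/N\Z)^2$, every $\Q$-linear relation among the real numbers
\[
1,\qquad\zeta_N^{x(\bfa)}(j)\quad(2\le j\le k),\qquad\zeta_N^{x(\bfa),y(\bfa)}(r,s)\quad(r\ge2,\ s\ge1,\ r+s\le k),
\]
where $(x,y)\in G$, follows from the double shuffle relations. More precisely, it involves only double zeta values, and its part of each weight $j$ vanishes in $\DZ(N)_j$.
\end{thm}

\begin{proof}
Apply Theorem~\ref{thm:frames}. The types of depth $0$ and $1$ carry no relations, since $\one_{x>0}x^{-j}$ and $\one_{x<0}(-x)^{-j}$ are independent. By Proposition~\ref{prop:inj}, the part of depth two and weight $j$ vanishes in $\calD_j$. All relations in $\calD_j$ among our finitely many symbols follow from a fixed finite set of relations \eqref{equ:DSlattice}. For all but $O(N)$ pairs $\bfa$, each of these becomes a relation \eqref{equ:DS}.
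\end{proof}

\begin{eg}
Consider the $4(k-2)$ convergent double zeta values of weight $k$ with residues $(a,b)$, $(b,a)$, $(a+b,a)$ and $(a+b,b)$. As in the proof of Proposition~\ref{prop:inj}, the only identities among their functions $\varphi$ are the $k-3$ relations \eqref{equ:DSlattice} with $r,s\ge2$. So for almost all $(a,b)$ these real numbers span a $\Q$-vector space of dimension exactly $3k-5$. For $k=4$ the unique relation is
\begin{multline*}
\zeta_N^{a,b}(2,2)+\zeta_N^{b,a}(2,2)\\
=\zeta_N^{a+b,a}(2,2)+\zeta_N^{a+b,b}(2,2)+2\zeta_N^{a+b,a}(3,1)+2\zeta_N^{a+b,b}(3,1).
\end{multline*}
\end{eg}

\begin{thm}\label{thm:words}
Fix $g$ and $k$. For all but $O(N^{g-\varepsilon})$ elements $(a_1,\dots,a_g)\in(\Z/N\Z)^g$, the number $1$ and all the values $\zeta_N^{a_{i_1},\dots,a_{i_d}}(\bfs)$, with $1\le i_1,\dots,i_d\le g$ and $\bfs$ admissible of weight at most $k$, are linearly independent over $\Q$.
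\end{thm}

\begin{proof}
Combine \eqref{equ:value}, Proposition~\ref{prop:words} and Theorem~\ref{thm:special}.
\end{proof}

\begin{rem}
(i) Since $\calU$ is an algebra, Theorem~\ref{thm:special} also governs polynomial relations of bounded degree. For instance, given $\bfs$ and $\delta$, the number $\zeta_N^{\bfa}(\bfs)$ is not algebraic of degree at most $\delta$ for almost all $\bfa$.

(ii) Since $\calU$ contains $\CC$ and Section~\ref{sec:functional} gives independence over $\CC(\alpha)$, the last three theorems remain true for relations with coefficients in any fixed finite-dimensional $\Q$-subspace of $\CC$. Examples are a number field, or the span of the classical multiple zeta values of bounded weight.

(iii) Exceptions do occur, as the $N$ pairs with $a=b$ show. The value of $\varepsilon$ given by our proof is very small.
\end{rem}

\section{A key result on the exceptional points of a line}\label{sec:key}

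We keep $e_1=1,e_2,\dots,e_T$, the vector $v$, the set $\calL$ and the sine product $S$ from the proof of Theorem~\ref{thm:special}. The letter $C$ denotes constants that depend only on these data. We first need a bound for denominators.

\begin{lem}\label{lem:lcm}
If $0<b<N$ and $J\ge1$, then $\lcm(b,b+N,\dots,b+(J-1)N)\le(4N^3)^J$.
\end{lem}

\begin{proof}
After dividing by $\gcd(b,N)$, it suffices to prove the bound $(4N^2)^J$ when $b$ and $N$ are coprime. Let $D$ be the least common multiple and $P$ the product of the $J$ terms. A power $q$ of a prime not dividing $N$ divides at least $\lfloor J/q\rfloor$ terms, and at least one term if $q\mid D$. So $D$ times the part of $J!$ prime to $N$ divides $P\lcm(1,\dots,J)$. That part of $J!$ is at least $J!/N^J$, while $P\le N^JJ!$ and $\lcm(1,\dots,J)\le4^J$.
\end{proof}

\begin{thm}\label{thm:key}
There is $\varepsilon>0$ such that, for every $N$ and every regular grid point $\beta$, the number $K$ of integers $0\le j<N$ for which $\beta+jv/N$ is exceptional is at most $CN^{1-\varepsilon}$.
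\end{thm}

\begin{proof}
We may assume that $K$ exceeds $\log N$ and any given constant $C$. Let $X$ be the set of the $K$ numbers $j/N$ in question. Put $y_i(t)=e_i(\beta+tv)$, and write $S(t)$ for $S(\beta+tv)$. Let $\sigma$ be the shift $t\mapsto t+1$.

Let $B\subset\Q(t)$ be the ring of rational functions without poles in $X+\Z$. It is a principal ideal domain. Let $\calA$ be the ring of meromorphic functions $B[y_2,\dots,y_T]$, and let $\calA_L$ be the $B$-span of the monomials of degree at most $L$. Ordered by degree and then lexicographically, with $y_2<\dots<y_T$, the monomials form a triangular family. By Lemma~\ref{lem:free}, each $\calA_L$ is a free direct summand of $\calA$. Its rank $m(L)$ is at most $(L+1)^T$. By Proposition~\ref{prop:line}, the functions $y_1,\dots,y_T$ form a basis of $\calA_1$.

\medskip\noindent\emph{Step 1: for $\tau\in X$, the ring $\calA/(t-\tau)\calA$ is a domain.}
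A meromorphic function on $\CC$ which is algebraic over $\Q(t)$ lies in $\overline\Q(t)$. So the algebraic closure of $\Q(t)$ in the fraction field of $\calA$ is $\Bbbk(t)$ for a number field $\Bbbk=\Q(\theta)$. The generic fibre of $\Bbbk[t,y_2,\dots,y_T]$ over $\Bbbk[t]$ is therefore geometrically integral. By the Bertini--Noether theorem \cite[9.7.7]{EGA}, all but finitely many closed fibres are then integral.

Hence, for $\calA'=\calA[\theta]$, the ring $\calA'/(t-\tau-j)\calA'$ is a domain for some integer $j$. Since $\sigma$ is an automorphism of $\calA'$, the same holds for $j=0$. Finally, Lemma~\ref{lem:free} applied to the products of powers of $\theta$ with monomials shows that $\calA$ is a direct summand of $\calA'$. So $\calA/(t-\tau)\calA$ embeds in a domain.

\medskip\noindent\emph{Step 2: choice of a module with few independent values.}
Fix $L_0\ge1$ with $(5/4)^{L_0}\ge(L_0+1)^T$, and put $m_0=(L_0+1)^T$. Since $m(0)=1$, there is $1\le L\le L_0$ with $m(L-1)\ge\frac45m(L)$.

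Call a $B$-submodule $\calN\subset\calA_L$ \emph{stable} if $\sigma\calN=\calN$. For such a module put
\[
\calN|_\tau=\{f(\tau):f\in\calN\}\subset\CC,\qquad p(\calN)=\sum_{\tau\in X}\dim_\Q\calN|_\tau.
\]
Note that $\calN|_{\tau+j}=\calN|_\tau$ for all $j\in\Z$.

For each $\tau\in X$, some nonzero rational combination $u$ of $y_1,\dots,y_T$ vanishes at $\tau$. The element $u$ is nonzero modulo $t-\tau$. By Step 1, the image of $u\calA_{L-1}$ in $\calA_L/(t-\tau)\calA_L$ has dimension $m(L-1)$. Evaluation at $\tau$ kills this image, so $\dim_\Q\calA_L|_\tau\le m(L)/5$. Now choose a nonzero stable $\calN$ for which the ratio $\mu=p(\calN)/\rank\calN$ is minimal. Then
\begin{equation}\label{equ:mu}
\mu\le K/5.
\end{equation}

We also need to know that most of the spaces $\calN|_\tau$ are nonzero. Consider the elements of $\calN$ whose leading basis monomial is as small as possible. Their leading coefficients, together with $0$, form a nonzero ideal stable under shifts. So one such element $f$ has leading coefficient $1$, and then $\sigma f=f$. The function $S^Lf$ has period $2$ and finitely many poles, so it is entire. Its exponential type is at most $C$. It is therefore a nonzero trigonometric polynomial with at most $C$ zeros in $[0,1)$. Thus the set $X'$ of $\tau\in X$ with $\calN|_\tau\ne0$ has at least $3K/4$ elements.

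\medskip\noindent\emph{Step 3: a nonzero determinant.}
Let $n$ be a large multiple of $4$, and put $E=Kn/4$. From now on the symbols $O$ and $o$ refer to $n\to\infty$, with everything else fixed, including $N$ and $\calN$.

Choose a $B$-basis $f_1,\dots,f_\nu$ of $\calN$ consisting of $\Z[t]$-linear combinations of monomials. For each $\tau\in X'$ choose a $\Q$-basis $\omega_{\tau,1},\omega_{\tau,2},\dots$ of $\calN|_\tau$. Consider the functions
\[
\Phi_{i,l}(t)=\binom{Nt}{l}f_i(t)\qquad(1\le i\le\nu,\ 0\le l<E).
\]
Form the rational matrix whose entry in row $(\tau,j,u)$ and column $(i,l)$ is the coefficient of $\omega_{\tau,u}$ in $\Phi_{i,l}(\tau+j)$, where $\tau\in X'$ and $0\le j<n$. It has $np(\calN)\le m_0Kn$ rows. By \eqref{equ:mu} and Proposition~\ref{prop:interp} below, its rows are linearly independent for large $n$. Let $\Delta$ be a nonzero maximal minor.

\medskip\noindent\emph{Step 4: the lower bound.}
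Let $Y(t)$ be the column of all monomials of degree at most $L$. Then $Y(t+1)=A(t)Y(t)$, where $A$ is unipotent triangular of size at most $m_0$. It is the restriction to the line of one of finitely many fixed matrices over $\calR$. We have
\[
Y(\tau+j)=A(\tau+j-1)\cdots A(\tau)\,Y(\tau).
\]
Each entry of this product of matrices is a sum of $n^{O(1)}$ products of at most $m_0$ entries of the factors. So it has absolute value at most $n^{O(1)}$.

The linear factors in the denominators of $A$ take values $(b+Ni)/N$ at these points. Here $|i|\le Cn$, and for each $\tau$ the integer $b$ takes at most $C$ values, all with $0<b<N$. By Lemma~\ref{lem:lcm}, applied to $b$ and to $N-b$, the entries of the products have a common denominator at most $\exp(Cn\log N+O(1))$ for each $\tau$.

Extend the coordinate functionals of $\calN|_\tau$ to $\Q$-linear functionals on $\calA_L|_\tau$. Their values on $Y(\tau)$ are rational numbers independent of $n$. Hence the coordinates of $f_i(\tau+j)$ obey the same two bounds. The numbers $\binom{N(\tau+j)}l$ are integers. Clearing denominators in each row gives
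\begin{equation}\label{equ:lower}
\log|\Delta|\ge-CKn^2\log N-o(n^2).
\end{equation}

\medskip\noindent\emph{Step 5: the upper bound.}
For each $\tau\in X'$ and $0\le j<n$, replace row $(\tau,j,1)$ by
\[
S(\tau+j)^L\sum_u\omega_{\tau,u}\cdot\big(\text{row }(\tau,j,u)\big).
\]
Since $|S(\tau+j)|=|S(\tau)|\ne0$, this changes $\log|\Delta|$ by $O(n)$. There are $h=n|X'|$ new rows, and each consists of the values of the entire functions $S^L\Phi_{i,l}$ at a point $t=\tau+j$ with $|t|\le n$.

Let $\Delta(z)$ be the determinant obtained by replacing $t$ by $zt$ in each new row. Expand these rows in powers of $z$. Two rows that contribute the same power are proportional, so $\Delta(z)$ vanishes at $0$ to order at least $h(h-1)/2$. By the Schwarz lemma,
\[
|\Delta(1)|\le K^{-h(h-1)/2}\max_{|z|=K}|\Delta(z)|.
\]
For $l<E$ and $|t|\le\rho n$ with $\rho\ge1$, we have
\[
\left|\binom{Nt}{l}\right|\le\frac{(N\rho n+E)^E}{E!}\le\left(\frac{15N\rho}K\right)^E.
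\]
So the entries of the old rows are at most $(15N/K)^En^{O(1)}$. For $|z|=K$, the entries of the new rows are at most $(15N/K)^EK^Ee^{CKn}n^{O(1)}$, because the $e_i$ are tame. Therefore
\[
\log|\Delta|\le-\Big(\frac{h^2}2-hE\Big)\log K+m_0KnE\log\frac{15N}K+CK^2n^2+o(n^2).
\]

Since $h\ge3Kn/4$, we have $h^2/2-hE\ge\frac3{32}K^2n^2$. We compare with \eqref{equ:lower}, divide by $K^2n^2$ and let $n\to\infty$. As $K\ge\log N$, the result is
\[
\frac3{32}\log K\le\frac{m_0}4\log\frac{15N}K+C.
\]
Hence $K^{1+3m_0}\le CN^{3m_0}$. This proves the theorem with $\varepsilon=1/(1+3m_0)$.
\end{proof}

\section{A linear algebra problem}\label{sec:linalg}

It remains to prove the independence of the rows in Step 3. We keep the notation of Section~\ref{sec:key}. Recall that $\calN$ has the basis $f_1,\dots,f_\nu$ and satisfies $p(\calN)=\mu\nu$. By its choice,
\begin{equation}\label{equ:minimal}
p(\calN')\ge\mu\rank\calN'
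\end{equation}
for every stable submodule $\calN'\subset\calN$.

\begin{prop}\label{prop:interp}
There is a constant $c$, independent of $n$, with the following property. If $E\ge\mu n+c$, then any numbers $\xi_{\tau,j}\in\calN|_\tau$, for $\tau\in X$ and $0\le j<n$, are the values at the points $\tau+j$ of a function $\sum P_if_i$ with $P_i\in\Q[t]$ of degree less than $E$.
\end{prop}

\begin{proof}
Identify $\calP=\bigoplus\Q[t]f_i$ with $\Q[t]^\nu$. The degree of a vector is the largest degree of its entries. Let $\calK\subset\calP$ be the submodule of functions that vanish at all the points $\tau+j$. By Lagrange interpolation, evaluation identifies $\calP/\calK$ with $\bigoplus_{\tau,j}\calN|_\tau$, which has dimension $n\mu\nu$.

Choose a reduced basis $b_1,\dots,b_\nu$ of $\calK$, that is, one whose leading coefficient vectors are linearly independent. Let $d_1\le\dots\le d_\nu$ be the degrees. Then
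\begin{equation}\label{equ:reduced}
\deg\sum_iq_ib_i=\max_i(\deg q_i+d_i),\qquad d_1+\dots+d_\nu=n\mu\nu.
\end{equation}
If $E\ge d_\nu$, the elements of $\calK$ of degree less than $E$ form a space of dimension $\nu E-n\mu\nu$. Evaluation is then surjective on the vectors of degree less than $E$. So we only need to show that $d_\nu\le\mu n+c$.

Let $q(t)$ be a common denominator of the matrix of $\sigma$ in the basis $(f_i)$. For $F\in\calK$ put
\[
F^\sharp=q(t)\prod_{\tau\in X}(t-\tau-n+1)\cdot\sigma F.
\]
The function $\sigma F$ vanishes at $\tau+j$ for $0\le j\le n-2$ and is holomorphic at $\tau+n-1$. Thus $F^\sharp\in\calK$. Moreover $\deg F^\sharp\le\deg F+c_1$, where $c_1\ge0$ does not depend on $n$.

Let $i$ be the least index with $d_{i+1}>d_i+c_1$, and put $i=\nu$ if there is none. By \eqref{equ:reduced}, the elements $b_1^\sharp,\dots,b_i^\sharp$ are combinations of $b_1,\dots,b_i$. So the $\Q(t)$-span $W$ of $b_1,\dots,b_i$ satisfies $\sigma W=W$, and $\calN'=W\cap\calN$ is a stable submodule of rank $i$.

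Every element of $\calN'$ is an element of $W\cap\calP$ divided by a polynomial without zeros in $X+\Z$. Hence, by Lagrange interpolation again, $W\cap\calK$ has codimension $np(\calN')$ in $W\cap\calP$. The module $W\cap\calK$ has the basis $b_1,\dots,b_i$. So every minor of size $i$ of the matrix $(b_1,\dots,b_i)$ is divisible by a polynomial of degree $np(\calN')$. One of these minors is nonzero, and \eqref{equ:minimal} gives
\[
d_1+\dots+d_i\ge np(\calN')\ge n\mu i.
\]
It follows that $d_i\ge\mu n$. By the choice of $i$ we get $d_1\ge\mu n-\nu c_1$. The second formula in \eqref{equ:reduced} now yields $d_\nu\le\mu n+\nu^2c_1$.
\end{proof}

This completes the proof of Theorem~\ref{thm:key}, and with it the proofs of all the theorems in Section~\ref{sec:main}.

\end{document}
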